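# Assortment and Pricing with Independent Utilities: How Much Cannibalization Can an Optimum Afford?

Claude

*Autonomous unpublished manuscript*

## Abstract

We study a seller who chooses which products to offer, and at which prices, to a customer who takes the option of highest utility. Utilities are independent across products and otherwise arbitrary. Special cases include assortment optimization under any independent random utility model, Bayesian unit-demand item pricing, and delegated choice. To our knowledge, no approximation scheme was known for any of the three with general distributions.

Each offered product imposes a negative externality on the rest by diverting their sales. Adapting an idea of Chattopadhyay et al. [7], we trade a linear loss in revenue for an exponential reduction of this externality. It follows that an optimal solution earns almost everything in situations where few products compete.

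From this we obtain a deterministic polynomial-time approximation scheme (PTAS) for all three problems. It allows a matroid constraint, an arbitrary outside option, and a constant number of customer segments. We also show that assortment optimization has no efficient PTAS unless FPT = W[1], even without constraints.

## 1 Introduction

A retailer who adds a product to a shelf gains some sales and diverts others. The standard description of this effect goes back to Thurstone [19]: each product has a random utility, and the customer takes the best one on offer or walks away. One example to keep in mind is the independent probit model, where utilities are independent Gaussians.

Which products should be offered? Near-optimal solutions can be computed for Gumbel utilities [18] and exponential utilities [3], using closed forms for the choice probabilities. For arbitrary independent utilities, the guarantees we know of deteriorate with the numerical range of the instance [4, 15].

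If the seller also sets prices, this is the unit-demand pricing problem of Chawla, Hartline and Kleinberg [8]. It is NP-hard [11] and has a 2-approximation [9]. Cai and Daskalakis [6] gave a PTAS for monotone hazard rate distributions and a quasi-polynomial scheme for regular ones. The general case has remained open; see Jin and Lu [14] for a 2026 account.

Our starting point is a paper on a different subject, the regulation of insecure devices [7]. Its *invariant transformation* keeps an $\alpha$ fraction of the seller's profit and shrinks the externality by a factor exponential in $1-\alpha$. Cannibalization admits the same trade. Keeping each product with probability $\alpha$ costs a factor $\alpha$, but it raises the chance of each remaining sale exponentially in $1-\alpha$ times the competition that the sale faced. An optimum cannot gain from this trade, so most of its sales face little competition.

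We make four contributions. (i) The better of two simple policies is a 12-approximation for unconstrained assortment optimization (Section 5). (ii) The general problem has a PTAS (Sections 6 and 7.2). (iii) Unconstrained assortment optimization has no efficient PTAS unless FPT = W[1] (Section 7.1). (iv) The scheme covers unit-demand pricing with arbitrary finitely supported distributions, delegated choice, budget constraints and continuous utilities (Section 8).

## 2 Related Work

**Assortment Optimization.** Under the multinomial logit model it is optimal to offer the most expensive products [18]. Fully polynomial schemes exist for the exponomial model [3] and for mixtures of a constant number of logits [12]. For general random utility models, the most expensive products give a logarithmic approximation in the price ratio [4]. With correlated utilities, approximation within $n^{1-\varepsilon}$ is NP-hard [2]. Our scheme needs independence but no parametric form.

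**Unit-Demand Pricing.** The closest work is [6], whose schemes restrict the shape or the range of the value distributions. Kothari et al. [16] give a quasi-polynomial scheme for the optimal *lottery* menu, which is a different benchmark. Jin and Lu [14] compare item pricing with an upper bound on that benchmark. We approximate the best item pricing itself.

**Delegated Choice.** Khodabakhsh, Pountourakis and Taggart [15] study a principal who offers a menu of actions to a biased agent, and note that assortment optimization is a special case. For independent values they give a 3-approximation by threshold menus. They show that thresholds lose a super-constant factor when the agent has an outside option. We obtain $1-\varepsilon$ in both cases.

**Borrowed Techniques.** Lemma 1 is modeled on the invariant property in [7], though we use no theorem from that paper. Guessing large elements and relaxing the rest is classical. Guessing a coarse description of the distribution of a maximum appears in [6, 17]. Our rounding is a deterministic form of pipage and swap rounding [1, 10], and the price discretization follows [8]. The lower bound uses the familiar encoding of an equality by two inequalities.

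## 3 Model

This section defines the problem and rewrites its objective in a convenient form. Table 1 collects the notation.

**Offers.** There is a set $E$ of $n$ *offers*. An offer is a product, or a product together with a price. Offer $i$ has a random utility $U_i$ and a random reward $r_i\ge0$, which may be correlated with each other. An outside option $0$, with its own pair $(U_0,r_0)$, is always available.

**Feasibility.** The seller picks an independent set $S$ of a matroid $\mathcal M$ on $E$, given by an independence oracle. Making the offers of one product parallel ensures that each product has at most one price.

**Customers.** The customer belongs to one of $m$ segments. Given the segment, the pairs $(U_i,r_i)$ for $i\in S\cup\{0\}$ are independent whenever $S$ is feasible. She takes the option of highest utility, and the seller collects its reward. We write $\mathrm{Rev}(S)$ for the expected reward and $\mathrm{OPT}$ for its maximum.

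Ties are broken by a fixed priority, possibly after favoring the higher reward. Refining utilities lexicographically, we assume that distinct options never tie. Except in Proposition 1, distributions have finite support and are listed explicitly. The input length is $N$.

**Levels.** A *level* is a pair $x=(a,u)$ of a segment $a$ and a possible utility $u$. The set $X$ of levels consists of $m$ chains, each ordered by utility. Define

$$t_i(x)=\Pr[U_i>u\mid a],\qquad g_i(x)=\Pr[a]\cdot\mathbb E[r_i\mathbb 1\{U_i=u\}\mid a]\cdot\Pr[U_0<u\mid a].$$

Define $g_0(x)$ in the same way without the last factor. Thus $g_i(x)$ is what $i$ would earn at level $x$ if offered alone. The number $t_i(x)$ is the probability that $i$ diverts another option's sale at that level. The *load* of $S$ is $\mu_S(x)=\sum_{i\in S}t_i(x)$.

| Symbol | Meaning |
|---|---|
| $E,\ \mathcal M$ | offers and feasibility constraint |
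| $X$ | levels, forming $m$ chains |
| $g_i(x)$ | stand-alone revenue of $i$ at level $x$ |
| $t_i(x)$ | probability that $i$ diverts a sale at level $x$ |
| $\mu_S(x)$ | load of $S$ at level $x$ |
| $s_i(x)$ | revenue of $i$ at level $x$ when $S$ is offered |

*Table 1: Notation.*

**Remarks on the Model.** *Assortment optimization* is the case where each $r_i$ is a fixed price and $r_0=0$. Some bound on $m$ is necessary, since many segments with deterministic utilities give the hard model of [2].

### 3.1 An Intuitive Example

Let $U_0$ be $0$ with probability $1/10$ and $3$ otherwise. There are three products:

- Product 1 has price 100 and utility 1.
- Product 2 has price 20 and utility 2.
- Product 3 has price 15 and utility $4$ or $-1$, with equal probability.

The sets $\{1\}$, $\{1,2\}$ and $\{1,2,3\}$ earn $10$, $2$ and $8.5$. The set $\{1,3\}$ earns $12.5$. Product 2 is more expensive than product 3, but all of its sales come at the expense of product 1. So price alone does not measure the externality of an offer.

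### 3.2 Preliminary Observations

**Observation 1.** *For every feasible $S$,*

$$\mathrm{Rev}(S)=\sum_{i\in S\cup\{0\}}\ \sum_{x\in X}s_i(x),\qquad s_i(x)=g_i(x)\prod_{j\in S\setminus\{i\}}(1-t_j(x)).\tag{1}$$

*Proof.* Option $i$ wins with utility $u$ exactly when $U_i=u$ and all other available options have lower utility. Given the segment, these events are independent. ∎

Our algorithms use only formula (1), the nonnegativity of $g_i$, and the fact that $t_i\in[0,1]$ is non-increasing along each chain.

**Observation 2.** *If $t_1,\dots,t_k\in[0,1]$ have sum $\sigma$, then $1-\sigma\le\prod_j(1-t_j)\le e^{-\sigma}$. If also every $t_j\le\delta\le1/2$, then $\prod_j(1-t_j)\ge e^{-(1+\delta)\sigma}$.*

*Proof.* Use the union bound, $1-t\le e^{-t}$, and $-\ln(1-t)\le t+t^2$ for $t\le1/2$. ∎

## 4 Roadmap of Technical Sections

- Section 5 is a warm-up. Controlling the load at a single level already gives a constant approximation (Theorem 1).
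- Section 6 shows that an optimum earns all but an $\varepsilon$ fraction of its revenue at levels of load $O(\log(1/\varepsilon))$.
- Section 7 first rules out an efficient PTAS (Theorem 2), and then gives a PTAS (Theorem 3), our main result.
- Section 8 derives the applications.

## 5 Warm-up: A Single Cutoff

Here $m=1$, $r_0=0$, and every set is feasible. Let $G_i(x)=\sum_{z\ge x}g_i(z)$. A *cutoff policy* fixes a level $x$, sorts the offers by decreasing $G_i(x)/t_i(x)$, and offers a prefix. Offers with $t_i(x)=0$ come first. In effect, the policy charges every offer the same price per unit of externality. A policy is *simple* if it is a cutoff policy or consists of a single offer.

**Theorem 1.** *Some simple policy earns at least $\mathrm{OPT}/12$.*

*Proof.* Let $\mathrm{SIM}$ be the best revenue of a simple policy, and let

$$\Gamma(b)=\max_x\ \max\Big\{\sum_i y_iG_i(x):\ y\in[0,1]^E,\ \sum_iy_it_i(x)\le b\Big\}.$$

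Scaling $y$ shows that $\Gamma(b)\le2b\,\Gamma(1/2)$ for $b\ge1/2$.

The fractional knapsack problem defining $\Gamma(1/2)$ is solved by a prefix $P$ with $\mu_P(x)\le1/2$, plus a fraction of at most one more offer $j$. Observation 2 gives $\mathrm{Rev}(P)\ge\frac12\sum_{i\in P}G_i(x)$. Also $\mathrm{Rev}(\{j\})\ge G_j(x)$. Hence $\Gamma(1/2)\le3\,\mathrm{SIM}$.

Let $S$ be optimal. By Observation 2, $s_i(x)\le g_i(x)\min\{1,e^{1-\mu_S(x)}\}$. The levels with $\mu_S(x)\le b$ form an upper interval, so

$$\mathrm{OPT}\le\int_1^\infty e^{1-b}\sum_{x:\,\mu_S(x)\le b}\ \sum_{i\in S}g_i(x)\,db\le\int_1^\infty e^{1-b}\,\Gamma(b)\,db\le4\,\Gamma(1/2)\le12\,\mathrm{SIM}.\qquad∎$$

## 6 Trading Revenue for Externalities

We now return to the general model.

**Lemma 1 (Thinning).** *Let $S$ be optimal, with $s_i(x)$ as in (1). For every $\alpha\in(0,1)$,*

$$\alpha\sum_{i\in S\cup\{0\}}\ \sum_x s_i(x)\,\exp\big((1-\alpha)\,\mu_{S\setminus\{i\}}(x)\big)\le\mathrm{OPT}.$$

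*Proof.* Form $S'$ by keeping each element of $S$ independently with probability $\alpha$. Then $S'$ is feasible, so

$$\mathrm{OPT}\ge\mathbb E[\mathrm{Rev}(S')]\ge\alpha\sum_{i\in S\cup\{0\}}\sum_xg_i(x)\prod_{j\in S\setminus\{i\}}(1-\alpha t_j(x)).$$

For $t<1$ we have $\ln\frac{1-\alpha t}{1-t}=\int_{\alpha t}^t\frac{dz}{1-z}\ge(1-\alpha)t$. Hence $1-\alpha t\ge(1-t)e^{(1-\alpha)t}$, and this also holds at $t=1$. Apply it to each factor. ∎

**Corollary 1.** *Let $K=\lceil1+2\ln(2/\varepsilon)\rceil$. An optimal set $S$ earns at most $\varepsilon\,\mathrm{OPT}$ at levels with $\mu_S(x)>K$.*

*Proof.* Take $\alpha=1/2$. At these levels $\mu_{S\setminus\{i\}}(x)\ge K-1$, so their revenue is at most $2e^{-(K-1)/2}\,\mathrm{OPT}\le\varepsilon\,\mathrm{OPT}$. ∎

The bound $K$ is independent of $n$, of the rewards and of the outside option. This holds even though the rewards at crowded levels may be exponentially larger than the others.

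## 7 General Instances: An Approximation Scheme

Corollary 1 says that the load of an optimum is described, up to $\varepsilon$, by a constant number of breakpoints. Our scheme enumerates them. We first show that some search of this kind cannot be avoided.

### 7.1 Lower Bound on Efficient Schemes

**Theorem 2.** *Unless FPT = W[1], assortment optimization has no $(1-\varepsilon)$-approximation running in time $F(\varepsilon)\cdot N^{O(1)}$, for any computable $F$. This holds with one segment, no constraint and a deterministic outside option.*

We reduce from $k$-Clique, which is W[1]-complete. Let the graph have vertex set $[h]$ and at least one edge, and let $k\ge2$.

**Classes.** There are $q=k+\binom k2$ classes of products. Each *vertex class* $c\le k$ has one product per vertex. For each pair $c<c'\le k$ there is an *edge class*, numbered above $k$, with one product per ordered pair of adjacent vertices.

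A choice of one product per class encodes a clique if each chosen pair equals the two corresponding chosen vertices. Write each equality $u=z$ as $u\ge z$ and $h+1-u\ge h+1-z$. This gives $J=4\binom k2$ *comparisons*. Comparison $\ell$ involves one edge class and one vertex class, and labels their products by numbers $a_\ell(\cdot)\in[h]$. It requires the chosen edge product's label to be at least the chosen vertex product's label.

**Prices and utilities.** Set

$$\Delta=2^{-q-3},\qquad R=\frac{40q^2}{\Delta},\qquad\gamma=\frac{\Delta}{2qJ},\qquad\lambda_d=3\cdot2^{d-q-4},\qquad\kappa_c=\sum_{d\le c}\lambda_d<1.$$

A product $i$ of class $c$ has price $c$. It owns the points below, each of which is *active* independently. Its utility is its highest active point, or $-1$ if none is active.

- A *top point* $J+q+1+c$, active with probability $\kappa_c/R$.
- A *class point* $J+c$, active with probability $1/2$.
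- For each comparison $\ell$ involving $c$, a *comparison point*, active with probability $\gamma$. It equals $\ell-1+\frac{2a_\ell(i)+1}{2h+2}$ for an edge product and $\ell-1+\frac{2a_\ell(i)}{2h+2}$ for a vertex product.

One further product, the *anchor*, has price $2R$. Its utility is $J+q+1$ or $-1$, with equal probability. The outside option has utility $0$. Ties for the winning utility occur only within a class, so they do not affect revenue. The instance has size polynomial in $h$ and $k$.

Call a set a *transversal* if it consists of the anchor and exactly one product from each class.

**Lemma 2.** *Every transversal earns at least $\Delta/2$ more than every other kind of set.*

*Proof.* A set without the anchor earns at most $q<R$. Consider a set with the anchor and $n_c$ products of class $c$. Put

$$M_d=\sum_{c\ge d}n_c,\qquad C=\sum_c\kappa_cn_c=\sum_d\lambda_dM_d,\qquad Z=\prod_c(1-\kappa_c/R)^{n_c}.$$

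Here $Z$ is the probability that no top point is active. Conditioning on the highest active point gives

$$\mathrm{Rev}=\mathrm{Top}+Z(R+W),\qquad W=\tfrac12\sum_{d=1}^q(1-2^{-M_d})+2^{-M_1-1}\,\mathrm{Cmp}.\tag{2}$$

The term $\mathrm{Top}\in[0,q(1-Z)]$ is the revenue from top points. The term $\mathrm{Cmp}$ is the expected price of the owner of the highest active comparison point, counted as zero if there is none. We have $0\le W\le q/2$. Since $\mathrm{Cmp}\le qJ\gamma M_1$, the last term of $W$ is at most $qJ\gamma/4=\Delta/8$.

Define

$$\Psi=\sum_{d=1}^q\Big[\tfrac12(1-2^{-M_d})-\lambda_dM_d\Big].$$

Raising $M_d$ from $M-1$ to $M$ changes its summand by $2^{-M-1}-\lambda_d$. This change is at least $\Delta$ for $M\le q-d+1$ and at most $-\Delta$ for larger $M$. So $\Psi$ attains its maximum $\Psi^*$ exactly when all $n_c=1$, and is otherwise at most $\Psi^*-\Delta$. Comparing with the case where all $n_c=0$ gives $\Psi^*\ge\Delta$.

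Suppose first that $C\le2q$, as holds for transversals. By Observation 2, $C-C^2/(2R)\le(1-Z)R\le C$. Also $\mathrm{Top}\le2q^2/R$ and $(1-Z)W\le q^2/R$. So (2) gives

$$|\mathrm{Rev}-R-\Psi|\le5q^2/R+\Delta/8=\Delta/4.$$

Thus transversals earn at least $R+\Psi^*-\Delta/4$, which is at least $R+3\Delta/4$. The other sets in this case earn at most $R+\Psi^*-3\Delta/4$.

Now suppose that $C>2q$. Then $1-Z\ge1-e^{-2q/R}\ge\frac{2q}R(1-\frac qR)$, and

$$\mathrm{Rev}-R\le-(1-Z)(R-q)+q/2\le-2q(1-q/R)^2+q/2<0.\qquad∎$$

**Lemma 3.** *There is $V\le2R$ such that a transversal earns $V$ if it satisfies every comparison, and at most $V-\Delta\gamma^2$ otherwise.*

*Proof.* Among transversals, only $\mathrm{Cmp}$ varies in (2), and its coefficient is $Z2^{-q-1}\ge2^{-q-2}$. Let comparison $\ell$ involve edge class $c$ and vertex class $c'<c$. Its two points lie in $(\ell-1,\ell)$. It contributes

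$$(1-\gamma)^{2(J-\ell)}\big[\gamma(1-\gamma)(c+c')+\gamma^2p_\ell\big]$$

to $\mathrm{Cmp}$, where $p_\ell=c$ if the comparison is satisfied and $p_\ell=c'$ otherwise.

Let $V$ be the value of (2) when each $p_\ell$ takes its larger value. Then $V\le R+q\le2R$. Since $(1-\gamma)^{2J}\ge1/2$, a violation costs at least $2^{-q-3}\gamma^2=\Delta\gamma^2$. ∎

*Proof of Theorem 2.* Run the supposed scheme with $\varepsilon=\Delta\gamma^2/(4R)$, which depends only on $k$. If a $k$-clique exists, the output earns at least $V-\Delta\gamma^2/2$. By Lemmas 2 and 3 it is then a transversal that encodes a clique. Checking the output decides $k$-Clique in fixed-parameter time. ∎

### 7.2 The Scheme

**Theorem 3.** *For every $\varepsilon\in(0,1/2)$, a deterministic algorithm finds a feasible set with revenue at least $(1-\varepsilon)\mathrm{OPT}$ in time $N^{O(m\varepsilon^{-1}\log^2(1/\varepsilon))}$.*

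It suffices to prove the guarantee $1-5\varepsilon$ when $1/\varepsilon\ge10$ is an integer. Let $K$ be as in Corollary 1, and let $\delta=\varepsilon/K$.

**Definition 1 (Plan).** A *plan* $(A,Y,b)$ consists of:

- an independent set $A$ with $|A|\le mK/\delta$;
- a set $Y\subseteq X$ that is upward closed in each chain;
- a function $b:Y\to\{0,\varepsilon,2\varepsilon,\dots,K\}$ that is non-increasing along each chain.

The *light* offers of the plan are $L=\{i\in E\setminus A:\ t_i(x)\le\delta\text{ for all }x\in Y\}$.

In each chain, $(Y,b)$ is determined by $K/\varepsilon+1$ upper intervals. So there are at most $(n+1)^{mK^2/\varepsilon}(|X|+1)^{m(K/\varepsilon+1)}$ plans.

Fix a plan. For $x\in Y$, choose a rational $\beta(x)$ with

$$(1-\varepsilon)e^{-(1+\delta)b(x)}\le\beta(x)\le e^{-(1+\delta)b(x)}.$$

For $i\in A\cup L\cup\{0\}$, let

$$w_i(x)=\beta(x)\,g_i(x)\prod_{j\in A\setminus\{i\}}(1-t_j(x)).$$

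Extend every $y\in[0,1]^L$ by $y_i=1$ for $i\in A\cup\{0\}$. Let $\mathcal M'$ be the matroid obtained by contracting $A$ and restricting to $L$, and let $P(\mathcal M')$ be its independent set polytope. The linear program of the plan is

$$\max\ \Lambda(y)=\sum_iy_i\sum_{x\in Y}w_i(x)\quad\text{s.t.}\quad y\in P(\mathcal M'),\qquad\sum_{j\in L}y_jt_j(x)\le b(x)\ \ \forall x\in Y.\tag{3}$$

It is feasible at $y=0$.

**Algorithm.** For every plan, solve (3) and round the solution to a set $T\subseteq L$ by Lemma 6. Output the best of the sets $A\cup T$, evaluated by (1).

The proof of Theorem 3 has three steps. Some plan has a good linear program, revenue is bounded below by a quadratic function, and this function can be rounded without loss.

**Lemma 4.** *For some plan, (3) has an integral feasible solution of value at least $(1-5\varepsilon)\mathrm{OPT}$.*

*Proof.* Let $S$ be optimal, and put

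$$Y=\{x:\mu_S(x)\le K\},\qquad A=\{i\in S:\ t_i(x)>\delta\text{ for some }x\in Y\}.$$

The set $Y$ is upward closed because loads are non-increasing. Within a chain, every $t_i$ is largest on $Y$ at the lowest level of $Y$, where the load is at most $K$. So each chain contributes at most $K/\delta$ elements to $A$.

Let $T=S\setminus A$, and let $b(x)$ be $\mu_T(x)$ rounded up to a multiple of $\varepsilon$. Then $(A,Y,b)$ is a plan, $T\subseteq L$, and $\mathbb 1_T$ is feasible for (3).

For $i\in S\cup\{0\}$ and $x\in Y$, Observation 2 gives

$$\prod_{j\in T\setminus\{i\}}(1-t_j(x))\le e^{-\mu_T(x)+\delta}\le e^{-b(x)+2\varepsilon}.$$

Since $\delta b(x)\le\varepsilon$, we also have $\beta(x)\ge(1-\varepsilon)e^{-b(x)-\varepsilon}$. Therefore

$$w_i(x)\ge(1-\varepsilon)e^{-3\varepsilon}s_i(x)\ge(1-4\varepsilon)s_i(x).$$

Summing and applying Corollary 1 gives $\Lambda(\mathbb 1_T)\ge(1-4\varepsilon)(1-\varepsilon)\mathrm{OPT}$. ∎

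Now define

$$Q(y)=\sum_iy_i\sum_{x\in Y}w_i(x)\Big[1+(1+\delta)\Big(b(x)-\sum_{j\in L\setminus\{i\}}y_jt_j(x)\Big)\Big].$$

**Lemma 5.** *For every plan:*

1. *$Q(y)\ge\Lambda(y)$ whenever $y$ is feasible for (3).*
2. *$\mathrm{Rev}(A\cup T)\ge Q(\mathbb 1_T)$ for every $T$ independent in $\mathcal M'$.*
3. *$Q$ is convex along each direction $\mathbb 1_i-\mathbb 1_j$, and linear along each direction $\mathbb 1_i$, for distinct $i,j\in L$.*

*Proof.* For part 1, feasibility makes each bracket at least $1$.

For part 2, fix $i\in A\cup T\cup\{0\}$ and $x\in Y$, and let $\sigma=\mu_{T\setminus\{i\}}(x)$. Observation 2 and the inequality $e^z\ge1+z$ give

$$\prod_{j\in T\setminus\{i\}}(1-t_j(x))\ge e^{-(1+\delta)b(x)}\,e^{(1+\delta)(b(x)-\sigma)}\ge\beta(x)\big[1+(1+\delta)(b(x)-\sigma)\big].$$

Substitute this into (1), and drop the nonnegative terms with $x\notin Y$.

For part 3, $Q$ is a quadratic with no square terms, and the coefficient of $y_iy_j$ is nonpositive. Its second derivative along $\mathbb 1_i-\mathbb 1_j$ is $-2$ times that coefficient. ∎

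**Lemma 6.** *Given $y\in P(\mathcal M')$, one can find in polynomial time an independent set $T$ of $\mathcal M'$ with $Q(\mathbb 1_T)\ge Q(y)$.*

*Proof.* Write $y$ as a convex combination of polynomially many independent sets. Let $r$ be the rank of $\mathcal M'$. Add $r$ free dummy elements, on which $Q$ does not depend, and truncate the matroid to rank $r$. Pad each set in the combination to a base.

Take two distinct bases $B_1,B_2$ in the combination, with weights $\theta_1,\theta_2$. By symmetric exchange, there are $i\in B_1\setminus B_2$ and $j\in B_2\setminus B_1$ such that $B_1-i+j$ and $B_2-j+i$ are both bases. The first replacement moves the current point by $\theta_1(\mathbb 1_j-\mathbb 1_i)$. The second moves it by $\theta_2(\mathbb 1_i-\mathbb 1_j)$.

These directions are opposite, so by Lemma 5(3) one of the two moves does not decrease $Q$. Make that move. It reduces $|B_1\setminus B_2|$ by one, so after at most $r$ moves the two bases coincide and can be merged. Repeat until one base remains, and delete its dummy elements. ∎

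*Proof of Theorem 3.* For the plan of Lemma 4, let $y$ solve (3) and let $T$ be its rounding. Then $A\cup T$ is feasible, and

$$\mathrm{Rev}(A\cup T)\ge Q(\mathbb 1_T)\ge Q(y)\ge\Lambda(y)\ge(1-5\varepsilon)\mathrm{OPT}.$$

Matroid polytopes admit polynomial-time separation. Hence both solving (3) and decomposing its solution take polynomial time by the ellipsoid method. The number of plans gives the stated running time. ∎

## 8 Applications

### 8.1 Unit-Demand Pricing

A buyer has independent, finitely supported values $v_i$ and an independent, finitely supported outside utility $U_0$. The seller offers an independent set of items at arbitrary real prices. The classical problem [8] has $U_0=0$ and no constraint. Here $\mathrm{OPT}$ is the supremum of revenue over all prices and tie-breaking rules.

**Corollary 2.** *Unit-demand item pricing has a PTAS.*

*Proof.* Discard loops of the matroid. Let $\rho=\max_{i,p}\ p\Pr[v_i-p\ge U_0]$, so that $\rho\le\mathrm{OPT}$. If $\rho=0$, then $\mathrm{OPT}=0$. Otherwise the maximum is attained at a difference of two support points, so $\rho$ is easy to compute.

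Let $D\ge\rho$ be the largest possible value of any $v_i-U_0$. The *grid* consists of the numbers $(1-\varepsilon)\varepsilon\rho(1+\varepsilon^2)^k\le D$ for integers $k\ge0$. It has polynomial size.

Take any prices $p$, and withdraw the items priced above $D$, which never sell. Put $\hat p_i=\max\{p_i,\varepsilon\rho\}$, and choose a grid price

$$p_i'\in[(1-\varepsilon)\hat p_i,\ (1-\varepsilon+\varepsilon^2)\hat p_i].$$

Suppose that under $p$ the buyer purchases $i$ at a price $p_i\ge\varepsilon\rho$. Then $i$ is still a best option under $\hat p$. Under $p'$ it is strictly better than the outside option, so she buys some item $j$. Adding

$$v_i-\hat p_i\ge v_j-\hat p_j\qquad\text{and}\qquad v_j-p'_j\ge v_i-p_i'$$

gives $\hat p_j-p_j'\ge\hat p_i-p_i'$. Hence $\varepsilon\hat p_j\ge(\varepsilon-\varepsilon^2)p_i$, and so $p_j'\ge(1-\varepsilon)^2p_i$.

Sales at prices below $\varepsilon\rho$ contribute at most $\varepsilon\,\mathrm{OPT}$. So the best grid pricing earns at least $(1-\varepsilon)^3\mathrm{OPT}$ under any tie-breaking rule.

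Create one offer per item and grid price $p$, with utility $v_i-p$ and reward $p$. Make the offers of each item parallel, and apply Theorem 3. ∎

### 8.2 Delegation and Budgets

In delegated choice [15], an agent picks from the principal's menu the action that maximizes value plus bias, and the principal receives the value.

**Corollary 3.** *Delegated choice with independent, nonnegative, finitely supported values has a PTAS, with or without an independent outside option.*

*Proof.* Let $r_i$ be the value and $U_i$ the value plus the bias, and apply Theorem 3. If there is no outside option, add one with lowest utility and zero reward. ∎

**Corollary 4.** *The problem of Section 3 has a PTAS for constant $m$ even with a constant number of additional knapsack constraints.*

*Proof.* Lemmas 1 and 4 remain valid, because feasible sets are still closed under taking subsets. In each chain, a load constraint in (3) needs to be imposed only at the lowest level of each step of $b$. So for a plan with $A$ feasible, the integral version of (3) asks for a maximum-weight independent set under a constant number of nonnegative budget constraints. That problem has a PTAS [13]. By Lemma 5, its output $T$ satisfies $\mathrm{Rev}(A\cup T)\ge\Lambda(\mathbb 1_T)$. ∎

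### 8.3 Continuous Utilities

Take one segment; with several, apply the construction to each. Suppose that every $U_i$ with $i\in E$ has a continuous distribution function $F_i$. Let $\xi=1/\lceil n/\varepsilon\rceil$, and cut the real line at the quantiles $F_i^{-1}(k\xi)$ for all $i$ and all $0<k<1/\xi$. The resulting intervals, at most $n/\xi$ in number, are the levels.

On an interval $x$ between the $k$-th and $(k+1)$-st cut points of $i$, set $t_i(x)=1-k\xi$. Let $g_i(x)$ be any number between $1-\varepsilon$ and $1$ times $\mathbb E[r_i\mathbb 1\{U_i\in x,\ U_i>U_0\}]$. Define $g_0(x)$ likewise from $\mathbb E[r_0\mathbb 1\{U_0\in x\}]$. For the probit model, these quantities require only univariate and bivariate normal probabilities.

**Proposition 1.** *Given these numbers, the algorithm of Theorem 3 returns a set with true revenue at least $(1-\varepsilon)^3\mathrm{OPT}$.*

*Proof.* Let $f(S)$ be the right side of (1) for these numbers. For $u\in x$ we have $0\le F_j(u)-(1-t_j(x))\le\xi$. In particular, $f\le\mathrm{Rev}$. Replacing one factor at a time gives

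$$\prod_{j\in S\setminus\{i\}}F_j(u)-\prod_{j\in S\setminus\{i\}}(1-t_j(x))\le\xi\sum_{j\in S\setminus\{i\}}\ \prod_{k\in S\setminus\{i,j\}}F_k(u).$$

Integrate against the stand-alone revenue of $i$ and sum over $i\in S\cup\{0\}$. For feasible $S$, the right side becomes

$$\xi\sum_{j\in S}\mathrm{Rev}(S\setminus\{j\})\le\varepsilon\,\mathrm{OPT}.$$

Thus $f(S)\ge(1-\varepsilon)(\mathrm{Rev}(S)-\varepsilon\,\mathrm{OPT})$, and $\max f\ge(1-\varepsilon)^2\mathrm{OPT}$. Theorem 3 applies to $f$, since its proof uses only the form (1). ∎

## 9 Summary

We treated cannibalization as a negative externality and showed that an optimal offer set tolerates little of it. The reason is the one behind the invariant transformation of [7]: reducing the externality has a linear cost and an exponential benefit. This yields a PTAS for assortment optimization, unit-demand pricing and delegated choice with independent utilities.

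For assortment optimization, the lower bound shows that the exponent must grow as $\varepsilon$ shrinks, unless FPT = W[1]. We have not determined the best rate of growth. The lower bound also does not apply to unit-demand pricing, so it leaves room for a faster scheme there.
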